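\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Po}{\mathcal{P}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\osc}{osc}
\numberwithin{equation}{section}

\begin{document}

\title[The doubly critical equation for an arbitrary norm]{Asymptotics and classification for the anisotropic doubly critical equation: arbitrary norms and infinite energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider positive solutions of
$$-\Delta_p^H u-\frac{\gamma}{[H^\circ(x)]^p}u^{p-1}=u^{p^*-1},\qquad 1<p<N,\quad 0<\gamma<\Big(\frac{N-p}{p}\Big)^p,$$
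where $H$ is any norm on $\R^N$, possibly neither differentiable nor strictly convex. No energy or growth condition is imposed. Near the origin and near infinity, every local solution is asymptotic either to a multiple of an explicit power of $H^\circ$ or to a single Fowler solution. Every solution in $\R^N\setminus\{0\}$ is a function of $H^\circ$, hence a ground state or a Fowler solution.
\end{abstract}

\maketitle

\section{Introduction and main results}

We study positive solutions of the anisotropic doubly critical equation
\begin{equation}\label{P}\tag{$\mathcal{E}_H$}
-\Delta_p^H u-\frac{\gamma}{[H^\circ(x)]^p}u^{p-1}=u^{p^*-1}
\end{equation}
in punctured balls, in exterior domains and in $\R^N\setminus\{0\}$. Here $1<p<N$, $p^*=Np/(N-p)$ and $0<\gamma<C_H:=((N-p)/p)^p$, while $H$ is an \emph{arbitrary} norm on $\R^N$ and $H^\circ$ is its dual. Put $F=H^p/p$. A function $u\in W^{1,p}_{loc}(\Omega)$ is a weak solution of $-\Delta_p^Hu=g$ if there is a measurable field $X$ with
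\begin{equation}\label{weak}
X\in\partial F(-\nabla u)\ \text{ a.e.},\qquad \dv X=g\ \text{ in }\D'(\Omega).
\end{equation}
For differentiable $H$ this is the usual notion for $\Delta^H_pu=\dv(H^{p-1}(\nabla u)\nabla H(\nabla u))$. We call a function \emph{radial} if it depends only on $H^\circ(x)$, and we write $\B_R=\{H^\circ<R\}$.

Let us first recall the Euclidean theory. For $p=2$ and $\gamma=0$, entire solutions and isolated singularities were described by Caffarelli, Gidas and Spruck \cite{CGS}. Zhang \cite{Zh} and Yang \cite{Ya} recently extended these results to $1<p<N$, still with $\gamma=0$. For $\gamma>0$, the solutions in the energy space $\D^{1,p}(\R^N)$ were classified by Terracini \cite{Te} when $p=2$, and by Oliva, Sciunzi and Vaira \cite{OSV} in general, on the basis of \cite{AFP,Xi}.

In the anisotropic setting reflections are not available. The works quoted in this paragraph assume that $H$ is $C^2$ away from the origin and uniformly convex. For $\gamma=0$, entire solutions were classified by Ciraolo, Figalli and Roncoroni \cite{CFR} in the energy space and by Le \cite{Le} in general. Let $0<\mu_1<\frac{N-p}{p}<\mu_2$ be the roots of
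\[
(p-1)\mu^p-(N-p)\mu^{p-1}+\gamma=0 .
\]
Esposito, Montoro, Sciunzi and Vuono \cite[Theorem 1.1]{EMSV} proved that a positive solution $u\in\D^{1,p}(\R^N)$ of \eqref{P} lies between two multiples of $[H^\circ]^{-\mu_1}$ near the origin, and between two multiples of $[H^\circ]^{-\mu_2}$ near infinity. Starting from these bounds, Li \cite{Li} has shown that such solutions are radial and unique up to dilation.

We remove both the energy assumption and every assumption on the norm, and our asymptotic result is local. A second behaviour then appears. A \emph{Fowler solution} is a solution of \eqref{P} of the form
\[
U(x)=[H^\circ(x)]^{-\frac{N-p}{p}}\,Y(\log H^\circ(x)),
\]
with $Y$ positive and periodic, possibly constant. Up to the dilations $U\mapsto\lambda^{(N-p)/p}U(\lambda\,\cdot)$, the positive radial solutions in $\R^N\setminus\{0\}$ are a one-parameter family of Fowler solutions and one \emph{ground state} $U_\gamma\in\D^{1,p}(\R^N)$; see Appendix \ref{app}.

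\begin{thm}\label{T1}
Let $H$ be any norm, $1<p<N$ and $0<\gamma<C_H$.
\begin{itemize}
\item[(i)] Let $u$ be a positive weak solution of \eqref{P} in $\B_1\setminus\{0\}$. Then, as $x\to0$, either $[H^\circ(x)]^{\mu_1}u(x)$ has a finite positive limit, or $u/U\to1$ for some Fowler solution $U$.
\item[(ii)] Let $u$ be a positive weak solution of \eqref{P} in $\R^N\setminus\overline{\B_1}$. Then, as $x\to\infty$, either $[H^\circ(x)]^{\mu_2}u(x)$ has a finite positive limit, or $u/U\to1$ for some Fowler solution $U$.
\end{itemize}
\end{thm}

\begin{thm}\label{T2}
Let $H$ be any norm, $1<p<N$ and $0<\gamma<C_H$. Every positive weak solution of \eqref{P} in $\R^N\setminus\{0\}$ is radial. Hence it is a dilation of $U_\gamma$ or a Fowler solution.
\end{thm}

\begin{rem}
The first alternative in Theorem \ref{T1} holds exactly when $u^{p^*}$ is integrable near the origin, respectively near infinity. So for $\gamma>0$ the bounds of \cite{EMSV} become limits, and Theorem \ref{T2} contains the classification of \cite{Li}. The orthotropic $p$-Laplacian and all crystalline norms are included. We do not treat $\gamma=0$, where translations produce solutions that are not radial about the origin.
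\end{rem}

One ingredient is the following extension of \cite[Theorem 1.3]{EMSV}. For Liouville theorems of this type under stronger assumptions on the operator, see \cite{FP,Hou}.

\begin{thm}\label{T3}
Let $H$ be any norm and let $G$ be a positive weak solution of
\begin{equation}\label{hom}
-\Delta_p^HG=\gamma[H^\circ(x)]^{-p}G^{p-1}\qquad\text{in }\R^N\setminus\{0\}.
\end{equation}
If $0<\gamma<C_H$, then $G$ is radial. If $\gamma=0$ and $[H^\circ]^{\frac{N-p}{p-1}}G$ lies between two positive constants, then it is constant.
\end{thm}

For a general norm we cannot appeal to $C^{1,\beta}$ estimates, to a strong comparison principle or to a linearized operator. Our main tool is a monotonicity formula built on the minima of $u$ over all balls (Proposition \ref{mono}). It is stable under uniform convergence of the solution and of the norm. The closest argument is that of Li \cite{Li}, who also works on superlevel sets and draws rigidity from the Hardy weight, by means of torsion functions as in \cite{GPSY}. We use instead the nearest point projection and the Jacobian estimate of Heintze and Karcher \cite{HK,HLMG}; compare \cite{CF}. The upper bound for $u$ follows the first-contact scheme of \cite{Zh,Le,Ya}, whose rigidity steps need new proofs here. One of these is a two-point maximum principle in the spirit of \cite{IL,AC}. The idea of fixing the Fowler phase through quadratic errors and the Pohozaev invariant is taken from \cite{Ya}.

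The material is arranged in the following way.
\begin{itemize}
\item Section \ref{S2} contains the basic tools for an arbitrary norm.
\item In Section \ref{S3} we prove comparison principles, Theorem \ref{T3} and the scale-invariant upper bound.
\item Section \ref{S4} is devoted to the monotonicity formula.
\item In Section \ref{S5} we prove Theorems \ref{T1} and \ref{T2}.
\item Appendix \ref{app} describes the radial solutions.
\end{itemize}

\section{Preliminaries}\label{S2}

\noindent{\bf Notation.} The letters $c,C$ denote positive constants that may change from line to line, and $f\asymp g$ means $cg\le f\le Cg$. We pass to subsequences without relabelling. We set
\[
r=H^\circ,\quad \omega=\frac{x}{r(x)},\quad p'=\frac p{p-1},\quad a=\frac{N-p}{p},\quad\alpha=\frac{N-p}{p-1},\quad\Gamma=r^{-\alpha}.
\]
Balls $\B_R(z)$, annuli, distances and Lipschitz constants refer to the norm $r$. A bar denotes the mean over $\partial\B_r$ for the cone measure, so that $\int f\,dx=N|\B_1|\int\bar f\,r^{N-1}dr$. For a solution of \eqref{weak} we write
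\[
\xi=-\nabla u,\qquad h=H(\xi),\qquad \xi_r=\xi\cdot\omega,\qquad X_r=X\cdot\nabla r,\qquad J=\overline{X_r},
\]
and $m(r)$, $M(r)$ are the minimum and the maximum of $u$ on $\partial\B_r$.

The convex conjugate of $F$ is $F^*=r^{p'}/p'$. Thus
\begin{equation}\label{struct}
X\cdot\xi=h^p=F(\xi)+F^*(X),\quad r(X)=h^{p-1},\quad |\xi_r|\le h,\quad |X_r|\le h^{p-1},
\end{equation}
and $(r^{N-1}J)'=r^{N-1}\bar g$. If $u=w(r)$ is radial, \eqref{struct} forces $X_r=-|w'|^{p-2}w'$. So $w$ solves the usual radial equation, and we may and do take $X=-|w'|^{p-2}w'\,\omega$. Since $r$ is differentiable almost everywhere,
\begin{equation}\label{single}
\partial F^*(X(x))\ \text{ is a single point for a.e.\ $x$, whenever $u$ is radial.}
\end{equation}
This fact replaces strict convexity. If $w>0$ is radial and $b=-r^{p-1}|w'|^{p-2}w'/w^{p-1}$, then
\begin{equation}\label{ric}
-\Delta^H_pw=\big(\gamma+rb'-Q(b)\big)\frac{w^{p-1}}{r^p},\qquad Q(b):=(p-1)|b|^{p'}-(N-p)b+\gamma .
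\end{equation}
The convex function $Q$ has the simple zeros $\mu_1^{p-1}$ and $\mu_2^{p-1}$.

The following classical estimates \cite{Se,Tr} (see also \cite[Section 2]{Le}) use only the inequalities $X\cdot\xi\ge c|\xi|^p$ and $|X|\le C|\xi|^{p-1}$. They therefore hold uniformly for all norms between $H/2$ and $2H$.
\begin{itemize}
\item[(E1)] Positive weak solutions of \eqref{P} are locally bounded away from the origin.
\item[(E2)] In \eqref{weak}, bounds for $|u|$ and $|g|$ give interior bounds for $u$ in $W^{1,p}$ and in $C^{\beta}$, for some $\beta\in(0,1)$. Moreover
$\osc_{\B_\ell(z)}u\le C\ell\big(\fint_{\B_{2\ell}(z)}h^p\big)^{1/p}+C\ell^{p'}\|g\|_\infty^{1/(p-1)}$.
\item[(E3)] If $u\ge0$ and $|g|\le Ku^{p-1}$ in $\B_{2R}(z)$, then $\sup_{\B_R(z)}u\le C\inf_{\B_R(z)}u$, with $C$ depending on a bound for $KR^p$.
\item[(E4)] If $u,g\ge0$ in $\B_{4R}(z)$, then $\int_{\B_R(z)}g\le CR^{N-p}(\inf_{\B_R(z)}u)^{p-1}$.
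\end{itemize}

\begin{lem}\label{comp}
Let $-\Delta_p^{H_j}u_j=g_j$, where the norms $H_j$ converge to $H$, and the continuous functions $u_j,g_j$ converge locally uniformly to $u,g$. Then $-\Delta_p^Hu=g$, with field a weak limit of the $X_j$. Moreover $h_j^p\rightharpoonup h^p$ as measures, and $J_j\to J$ uniformly on compact annuli.
\end{lem}

\begin{proof}
By (E2) we have $\xi_j\rightharpoonup\xi$ in $L^p_{loc}$ and $X_j\rightharpoonup X$ in $L^{p'}_{loc}$, with $\dv X=g$. Testing with $\zeta u_j$ and $\zeta u$ shows that $\int\zeta X_j\cdot\xi_j\to\int\zeta X\cdot\xi$. By \eqref{struct} and lower semicontinuity, $F(\xi)+F^*(X)\le X\cdot\xi$, that is, $X\in\partial F(\xi)$. Finally, the $J_j$ are equi-Lipschitz and converge weakly to $J$.
\end{proof}

We fix norms $H_k\to H$ that are smooth away from the origin and uniformly convex.

\begin{lem}\label{approx}
Let $-\Delta_p^Hu=g$ in $\Omega$, with $u,g$ locally H\"older continuous, and let $D\Subset\Omega$ be open. There are solutions of
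\[
-\Delta_p^{H_k}u_k=g+u-u_k\quad\text{in }D
\]
with $u_k\to u$ locally uniformly. If $\Omega=\R^N$ and $u,g$ are bounded and uniformly continuous, the same holds with $D=\R^N$ and uniform convergence. In both cases $u_k$ is $C^1$, and it is $C^2$ on $\{\nabla u_k\neq0\}$.
\end{lem}

\begin{proof}
Let $u_k$ minimize $\int_D\big(H_k^p(\nabla v)/p-gv+\frac12(v-u)^2\big)$ in $u+W_0^{1,p}(D)$. By truncation $|u_k|\le\sup|u|+\sup|g|$, and $u_k$ is bounded in $W^{1,p}(D)$. Its regularity follows from \cite{To} and Schauder theory. By convexity,
$(X_k-X)\cdot(\xi_k-\xi)\ge-o(1)(|\xi_k|^p+|\xi|^p)$.
Testing the difference of the equations with $u_k-u$ thus gives $u_k\to u$ in $L^2(D)$. By (E2) the convergence is locally uniform.

In the second case we obtain $u_k$ by letting $D$ exhaust $\R^N$. Suppose that the convergence is not uniform. After translations, Lemma \ref{comp} yields two bounded, uniformly continuous solutions for the norm $H$ whose difference $e\not\equiv0$ satisfies $\dv(X'-X)=-e$. Their fields $X,X'$ are uniformly bounded in $L^1$ on unit balls. Test with $\zeta\operatorname{sign}(e)(|e|-\delta/2)_+$, where $\zeta$ is a cut-off between $\B_R$ and $\B_{2R}$, $R\ge1$. By the monotonicity of $\partial F$, and then by uniform continuity,
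\[
|\{|e|>\delta\}\cap\B_R|\le\frac{C_\delta}{R}\int_{\{|e|>\delta/2\}\cap\B_{2R}}|X'-X|\le\frac{C_\delta}{R}\,|\{|e|>\delta/4\}\cap\B_{3R}|.
\]
After $N+1$ iterations the left side is at most $C_\delta/R$. Hence $e\equiv0$, a contradiction.
\end{proof}

Next we consider positive continuous solutions of
\begin{equation}\label{gen}
-\Delta_p^Hu=Vu^{p-1}+\varepsilon u^{p^*-1},
\end{equation}
with $V$ locally Lipschitz and $\varepsilon\ge0$ constant. For a.e.\ $r$ we define
\[
\Po_0(r)=r^N\,\overline{X_r\xi_r-h^p/p}-ar^{N-1}\,\overline{uX_r},\qquad
\Po(u,r)=\Po_0(r)+r^N\,\overline{Vu^p/p+\varepsilon u^{p^*}/p^*}.
\]

\begin{lem}\label{poh}
If \eqref{gen} holds in an annulus centred at $0$ and $V=\gamma r^{-p}$, then $\Po(u,r)$ equals a constant $\Po(u)$. If \eqref{gen} holds in a ball centred at $0$, then
$N|\B_1|\,\Po(u,r)=\int_{\B_r}(V+\frac1p x\cdot\nabla V)u^p$.
\end{lem}

\begin{proof}
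Let $g$ be the right side of \eqref{gen}. The function $u_\lambda=u(\lambda\,\cdot)$ has field $X_\lambda=\lambda^{p-1}X(\lambda\,\cdot)$ and right side $g_\lambda=\lambda^pg(\lambda\,\cdot)$. For a test function $\zeta\ge0$, convexity gives
\begin{align*}
0&\le\int\zeta\big[F(\xi_\lambda)-F(\xi)-X\cdot(\xi_\lambda-\xi)\big]\le\int\zeta(X_\lambda-X)\cdot(\xi_\lambda-\xi)\\
&=\int(u_\lambda-u)\big[\zeta(g_\lambda-g)+(X_\lambda-X)\cdot\nabla\zeta\big]=o(|\lambda-1|).
\end{align*}
Here we used that $u_\lambda-u=O(|\lambda-1|)$ in $L^p_{loc}$ and $X_\lambda\to X$ in $L^{p'}_{loc}$. So the first integral has zero derivative at $\lambda=1$, which reads
\[
\int\big[(p-N)\zeta-x\cdot\nabla\zeta\big]F(\xi)=\int(x\cdot\nabla u)(\zeta g+X\cdot\nabla\zeta).
\]
Adding the equation tested with $a\zeta u$, we obtain
\[
\dv\Big[(x\cdot\xi-au)X+x\Big(\frac{Vu^p}{p}+\frac{\varepsilon u^{p^*}}{p^*}-\frac{h^p}{p}\Big)\Big]=\Big(V+\frac{x\cdot\nabla V}{p}\Big)u^p .
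\]
It remains to test with radial functions.
\end{proof}

The last lemma says that the spherical means behave like a radial solution, up to quadratic errors.

\begin{lem}\label{means}
Let \eqref{weak} hold in $A=\{1/4<r<4\}$, with $|u|\le K$ and $s:=J^{1/(p-1)}\in[1/K,K]$. Then
\[
\int_{1/2}^2\Big(|\bar u'+s|+\Big|\Po_0-r^{N-1}J\Big(\frac{rs}{p'}-a\bar u\Big)\Big|\Big)dr\le C_K\int_A\big((u-\bar u)^2+(g-\bar g)^2\big).
\]
\end{lem}

\begin{proof}
Put $q=\max\{p,2\}$ and
\[
\D=(X-J\omega)\cdot(\xi-s\nabla r)=(h^{p-1}-s^{p-1})(h-s)+s(h^{p-1}-X_r)+s^{p-1}(h-\xi_r).
\]
The three terms on the right are nonnegative. We have
\begin{gather}
|X_r-J|\le C(\D^{1/2}+\D^{1-1/q}),\label{q1}\\
\big|X_r-J-(p-1)s^{p-2}(\xi_r-s)\big|+\Big|X_r\xi_r-\frac{h^p}p-\frac{s^p}{p'}-s(X_r-J)\Big|\le C\D.\label{q2}
\end{gather}
Indeed, if $h\ge2K$ then $\D\ge ch^p$, and both bounds are clear. If $h\le2K$, then $(h-s)^2$, $h^{p-1}-X_r$ and $h-\xi_r$ are at most $C\D$, and we use Taylor's formula at $h=s$.

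Let $\phi=u-\bar u$. Test $\dv(X-J\omega)=g-\bar g$ with $\zeta^q\phi$, where $\zeta$ is a radial cut-off. Since $X_r-J$ has zero mean on spheres, we get
\[
\int\zeta^q\D=\int\zeta^q\phi\,(g-\bar g)+q\int\zeta^{q-1}\zeta'\phi\,(X_r-J).
\]
By \eqref{q1}, Young's inequality and $|\phi|^q\le C\phi^2$, it follows that $\int\zeta^q\D\le C\int_A(\phi^2+(g-\bar g)^2)$. To conclude, take means in \eqref{q2} and note that $|\overline{uX_r}-\bar uJ|=|\overline{\phi(X_r-J)}|\le C\,\overline{\D+\phi^2}$.
\end{proof}

\section{Comparison principles and preliminary asymptotic estimates}\label{S3}

For $u>0$ with field $X$, $\varphi\ge0$ and $\tau=\varphi/u$, Picone's inequality takes the form
\begin{equation}\label{picone}
L(\varphi,u):=H^p(\nabla\varphi)+X\cdot\nabla\frac{\varphi^p}{u^{p-1}}=p\big[F(-\nabla\varphi)+F^*(\tau^{p-1}X)+\tau^{p-1}X\cdot\nabla\varphi\big]\ge0.
\end{equation}

\begin{lem}\label{cp}
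Let $D$ be a bounded open set, let $u_1,u_2\in C(\overline D)$ solve $-\Delta_p^Hu_i=g_i\in L^\infty_{loc}(D)$, and let one of them be radial about some point. Assume that either
\begin{itemize}
\item[(i)] $g_1\le g_2$, or
\item[(ii)] $u_1,u_2>0$ in $\overline D$ and $g_1/u_1^{p-1}\le g_2/u_2^{p-1}$.
\end{itemize}
If $u_1\le u_2$ on $\partial D$, then $u_1\le u_2$ in $D$.
\end{lem}

\begin{proof}
Replacing $u_2$ by $u_2+\delta$ or by $(1+\delta)u_2$, we may assume $D'=\{u_1>u_2\}\Subset D$. In case (i), testing with $(u_1-u_2)_+$ gives $(X_1-X_2)\cdot(\xi_1-\xi_2)=0$ in $D'$. Hence $\xi_1\in\partial F^*(X_2)$ and $\xi_2\in\partial F^*(X_1)$ there, and $\xi_1=\xi_2$ by \eqref{single}. In case (ii), testing with $(u_1^p-u_2^p)_+/u_i^{p-1}$ gives $L(u_1,u_2)=L(u_2,u_1)=0$ in $D'$. Then $\nabla\log u_1=\nabla\log u_2$ in $D'$ by \eqref{picone} and \eqref{single}. In both cases $D'$ is empty.
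\end{proof}

From now on, \emph{the end} is the origin in case (i) of Theorem \ref{T1}, and infinity in case (ii).

\begin{lem}\label{min}
Let $u$ be continuous and $-\Delta_p^Hu\ge g_0(r)\ge0$ in an annulus, with $g_0$ continuous. Then $m$ is a concave function of $\Gamma$, and $\Phi=-r^{N-1}|m'|^{p-2}m'$ satisfies
\begin{equation}\label{flux}
\Phi(r_2)-\Phi(r_1)\ge\int_{r_1}^{r_2}g_0\,r^{N-1}dr\qquad\text{for a.e. }r_1<r_2.
\end{equation}
If $u$ is as in Theorem \ref{T1}, then $-rm'\ge cm$ near the end. If $u$ is as in Theorem \ref{T2}, this holds on $(0,\infty)$.
\end{lem}

\begin{proof}
Compare $u$ in $\{r_1<r<r_2\}$ with the radial solution of $-\Delta_p^Hw=0$ that equals $m$ at $r_1$ and $r_2$. This gives the concavity. Doing the same with $-\Delta_p^Hw=g_0$ and comparing derivatives at $r_1$ and $r_2$ gives \eqref{flux}.

Now take $g_0=\gamma r^{-p}m^{p-1}$. If $u$ is defined near the origin, then $\Phi\ge0$, because a positive concave function on a half-line is nondecreasing. In the exterior case $\Phi\ge0$ for large $r$: otherwise $m$ increases, and \eqref{flux} gives $\Phi\to+\infty$. Then \eqref{flux} on $(r/2,r)$ yields $\Phi(r)\ge cr^{N-p}m(r)^{p-1}$.
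\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
\emph{Step 1.} Suppose that $y=r^\mu G\asymp1$, where $\mu>0$ and $Q(\mu^{p-1})=0$. Put
\[
\hat\xi=-r\nabla\log G,\qquad k=H(\hat\xi),\qquad \hat X_r=(r/G)^{p-1}X_r,\qquad \theta=(N-p+1)/\mu .
\]
Let $\zeta$ be a cut-off in $\log r$, equal to $1$ on $[-n,n]$ and supported in $[-n-1,n+1]$. We test \eqref{hom} with $\zeta r^{p-N}G^{1-p}y^\theta$, and we integrate $\zeta r^{-N}x\cdot\nabla y^\theta$ by parts. By (E2), uniformly in $n$,
\[
\int\zeta y^\theta\Big[\Big(\frac{\gamma}{\mu^p}+\frac1\mu\Big)k^p-\hat X_r-\gamma\Big]\frac{dx}{r^N}=O(1),\qquad
\int\zeta y^\theta(\hat\xi\cdot\omega-\mu)\frac{dx}{r^N}=O(1).
\]
Since $\hat X_r\le k^{p-1}\le k^p/(p'\mu)+\mu^{p-1}/p$, the square bracket is at least $(\frac{\gamma}{\mu^p}+\frac1{p\mu})(k^p-\mu^p)$. Therefore
\[
\int_{\R^N}\big[k^p-\mu^p-p\mu^{p-1}(\hat\xi\cdot\omega-\mu)\big]\frac{dx}{r^N}<\infty .
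\]
The integrand is nonnegative and convex in $\hat\xi$. For a.e.\ $x$ it vanishes only at $\hat\xi=\mu\nabla r$, by \eqref{single}. By lower semicontinuity, every limit of $R^\mu G(R\,\cdot)$ as $R\to0$ or $R\to\infty$ is a positive multiple of $r^{-\mu}$.

\emph{Step 2.} On any annulus, \eqref{hom} has a positive radial solution $w$ with boundary values $m$. It is obtained by minimization, thanks to Hardy's inequality. By Lemma \ref{cp},
\begin{equation}\label{sandwich}
w\le G\le\Big(\max_{\text{boundary}}M/m\Big)\,w .
\end{equation}
So $G$ is radial as soon as $\liminf M/m=1$ both at $0$ and at $\infty$. For $\gamma=0$ this follows from Step 1, and a radial solution comparable to $\Gamma$ is a multiple of $\Gamma$.

Let $\gamma>0$. By (E3), $M\le Cm$. Hence \eqref{sandwich} on expanding annuli produces a radial solution $w\asymp G$ in $\R^N\setminus\{0\}$. By \eqref{ric}, $rb'=Q(b)$ on $(0,\infty)$. Solutions of this equation with values outside $[\mu_1^{p-1},\mu_2^{p-1}]$ blow up at a finite value of $\log r$. So $b$ tends to a zero of $Q$ at $0$ and at $\infty$. Thus every limit of $G(R\,\cdot)/w(R)$ at $0$ or at $\infty$ satisfies the assumption of Step 1. A diagonal argument gives $\liminf M/m=1$ at both places.
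\end{proof}

We now identify the blow-up profiles. The function
\[
U_0=(1+c_*r^{p'})^{-a},\qquad c_*=\alpha^{-1}N^{-1/(p-1)},
\]
solves $-\Delta_p^HU_0=U_0^{p^*-1}$. With $\kappa=c_*^{-a}$ and $\theta=p(N-1)/(N-p)$, we have $U_0\le\kappa\Gamma$, $U_0/\Gamma\to\kappa$ at infinity, and
\begin{equation}\label{bubble}
\int_{\R^N} U_0^{p^*-1}=N|\B_1|(\alpha\kappa)^{p-1},\qquad |U_0'|^p=\frac{p'}{p^*}\big(U_0^\theta-U_0^{p^*}\big).
\end{equation}

\begin{prop}\label{profile}
If $-\Delta_p^Hu=u^{p^*-1}$ in $\R^N$ and $0<u\le u(0)=1$, then $u=U_0$.
\end{prop}

\begin{proof}
\emph{Step 1: a two-point inequality.} Let $\rho\in C^2(\R)$ with $\rho'<0$, and put $S=-1/\rho'$ and $f=\rho(u)$. Let $\Lambda\in C^2([0,\ell_0])$ satisfy $\Lambda(0)=0$, $\Lambda'>0$ and $\Lambda(\ell_0)>\osc f$. Assume that
\begin{equation}\label{sup}
\sup_{r(y-x)\le\ell_0}\big[f(y)-f(x)-\Lambda(r(y-x))\big]>0 .
\end{equation}
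We claim that some limit $(t_1,t_2,\ell)$ of triples $(u(x),u(y),r(y-x))$ satisfies $t_1>t_2$, $0<\ell\le\ell_0$ and
\begin{equation}\label{two}
\sigma^2k(t_2)-k(t_1)-(p-1)(1+\sigma^2)\frac{\Lambda''(\ell)}{L}\le\frac{(N-1)(\sigma-1)^2}{\ell}\qquad\forall\sigma\in\R,
\end{equation}
where $L=\Lambda'(\ell)$ and $k(t)=t^{p^*-1}(LS(t))^{1-p}+(p-1)LS'(t)$.

Replace $u,H,r$ by the approximations $u_j,H_j,H_j^\circ$ of Lemma \ref{approx}, and omit the index. The supremum \eqref{sup} changes by $o(1)$ as $j\to\infty$. For fixed $j$ we translate along a maximizing sequence and pass to the limit. So we may assume that the supremum is attained at a pair $(x,y)$. Then $c\le\ell=r(y-x)<\ell_0$, by uniform continuity, and $\nabla f(x)=\nabla f(y)=L\nabla r(y-x)\ne0$. At both points $n=\nabla H(\nabla f)$ equals $(y-x)/\ell$. With $\K=\dv n$, the equation $\dv(h^{p-1}n)=u_+^{p^*-1}+o(1)$ becomes
\[
\K=k(u)-(p-1)L^{-1}D^2f[n,n]+o(1).
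\]
Moving one point at a time in the direction $n$ gives $D^2f(y)[n,n]\le\Lambda''$ and $-D^2f(x)[n,n]\le\Lambda''$. Moving the pair in the directions $(e,\sigma e)$ gives
\[
\sigma^2D^2f(y)-D^2f(x)\le(\sigma-1)^2\big(LD^2r+\Lambda''\nabla r\otimes\nabla r\big)(y-x).
\]
Take the trace against $D^2H(\nabla r)\ge0$. This matrix annihilates $\nabla r$, and $\operatorname{tr}(D^2H(\nabla r)D^2r)=\dv\omega=(N-1)/r$. We get $\sigma^2\K(y)-\K(x)\le(N-1)(\sigma-1)^2/\ell$, and \eqref{two} follows as $j\to\infty$.

\emph{Step 2: $u$ is Lipschitz.} Take $\rho(t)=-t$, $\ell_0=1$, $\Lambda=A(3\ell-\ell^2)$ and $\sigma=1$. Then \eqref{two} gives $4(p-1)/3\le A^{1-p}$. So \eqref{sup} fails for large $A$.

\emph{Step 3: the sharp gradient bound.} Fix $c_0>0$ and put $A_1=c_0+1/p^*$. For small $\delta>0$ let $\psi$ solve
\[
\psi''=-\frac{2}{c_0}(t+\delta)^{\frac1a-2}(\psi-t\psi')\ \text{ on }[0,1],\qquad\psi(0)=\delta,\quad\psi'(0)=1.
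\]
The function $q=\psi-t\psi'$ satisfies $q'=\frac2{c_0}t(t+\delta)^{1/a-2}q$. Hence $\delta\le q\le C\delta$ and $\int_0^1|\psi''|\to0$ as $\delta\to0$. So $\psi'$ and $\psi/(t+\delta)$ tend to $1$ uniformly. For $A\ge A_1$ define $S=S_A$ on $[0,1]$ by
\[
\frac{S^p}{p'}+\frac{t^{p^*}}{p^*}=A\psi^\theta=:\Psi ,
\]
and let $\rho_A'=-1/S_A$. As $\theta<p^*$, we have $S^p\ge c_0(t+\delta)^\theta$ for small $\delta$. When $L=1$ we have $k=\Psi'/S^{p-1}>0$. Put $\varrho=(N-1)/k$. Using $p'(\theta-1)=\frac{N\theta}{N-1}=\theta+\frac1a=p^*$, we compute
\begin{equation}\label{strict}
\frac{d\varrho}{d\rho_A}-1=\frac{N-1}{\Psi'}\Big(S^p\frac{\Psi''}{\Psi'}+t^{p^*-1}-\frac{N\Psi'}{N-1}\Big)=\frac{N-1}{\Psi'}\Big(S^p\frac{\psi''}{\psi'}+t^{p^*-1}\frac q\psi\Big)<0 .
\end{equation}
Indeed the last bracket is at most $(-1+o(1))\,q\,(t+\delta)^{p^*-2}$ as $\delta\to0$, uniformly in $A$.

Fix such a small $\delta$. By Step 2 there is a least $A^*\ge A_1$ with $h\le S_{A^*}(u)$ a.e. Suppose $A^*>A_1$, and let $A\uparrow A^*$. The Lipschitz constant of $f=\rho_A(u)$ is larger than $1$ and tends to $1$. So \eqref{sup} holds with $\Lambda(\ell)=\ell$. Choosing $\sigma=1+\ell/\varrho(t_1)$ in \eqref{two}, we find $\varrho(t_2)-\varrho(t_1)\ge\ell$. On the other hand \eqref{strict} gives, with $c\in(0,1)$ independent of $A\in[A_1,A^*]$,
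\[
\varrho(t_2)-\varrho(t_1)\le(1-c)\big(\rho_A(t_2)-\rho_A(t_1)\big)\le(1-c)(1+o(1))\,\ell .
\]
This is a contradiction. Hence $A^*=A_1$, and $\int_{u(x)}^1dt/S_{A_1}\le r(x)$ for all $x$. Let $\delta\to0$ and then $c_0\to0$. By \eqref{bubble} we obtain $u\ge U_0$.

\emph{Step 4.} Integrating \eqref{picone} with $\varphi$ a cut-off of $U_0$, and removing the cut-off, we get
$\int u^{p^*-p}U_0^p\le\int H^p(\nabla U_0)=\int U_0^{p^*}$. Since $u\ge U_0$, this forces $u=U_0$.
\end{proof}

\begin{prop}\label{upper}
If $u$ is as in Theorem \ref{T1}, then $u\le Cr^{-a}$ near the end.
\end{prop}

\begin{proof}
\emph{Step 1: choice of the points.} Suppose that $r^au\to\infty$ along points $\hat x_j$ tending to the end. Let $x_j^0$ maximize $\big(r(\hat x_j)/2-r(x-\hat x_j)\big)u^{1/a}$, and put $r_j=r(x_j^0)$. Then $r_j^au(x_j^0)\to\infty$. By (E3), $u\asymp u(x_j^0)$ on the ball of radius $u(x_j^0)^{-1/a}$ about $x_j^0$. Comparison with a radial solution of $\Delta_p^Hw=0$ vanishing on $\partial\B_{r_j/2}(x_j^0)$ gives
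\begin{equation}\label{low}
u^{p-1}\ge c\,u(x_j^0)^{-1}r_j^{p-N}\qquad\text{in }\B_{r_j/8}(x_j^0).
\end{equation}
In this ball let $x_j$ maximize $d^Nu$, where $d(x)=r_j/8-r(x-x_j^0)$. Put
\[
d_j=d(x_j),\qquad\lambda_j=u(x_j)^{-1/a},\qquad D_j=d_j/\lambda_j,\qquad v_j=u(x_j+\lambda_j\,\cdot)/u(x_j).
\]
Then
\begin{equation}\label{pick}
d_j^Nu(x_j)\ge(r_j/8)^Nu(x_j^0).
\end{equation}
As $a<N$, it follows that $D_j\to\infty$. Moreover $v_j\le(1-r/D_j)^{-N}$ in $\B_{D_j}$. By Proposition \ref{profile}, $v_j\to U_0$ locally uniformly.

Let $\rho_j\le D_j/2$ be the largest radius such that $v_j\le2U_0$ in $\B_{\rho_j}$. Then $\rho_j\to\infty$, and $G_j=\rho_j^\alpha v_j(\rho_j\,\cdot)$ solves
\begin{equation}\label{Gj}
-\Delta_p^HG_j=V_jG_j^{p-1}+\rho_j^{-p'}G_j^{p^*-1},\qquad V_j=\gamma\,r(\cdot+z_j)^{-p},\quad z_j=\frac{x_j}{\lambda_j\rho_j}.
\end{equation}
Since $r(z_j)\ge14$, we have $V_j+\frac1px\cdot\nabla V_j\ge V_j/2$ in $\B_1$. Also $V_j\to V$ uniformly in $\B_1$, where $V\equiv0$ or $\inf V>0$.

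\emph{Step 2: the limit in $\B_1$.} As $G_j\le2\kappa\Gamma$ in $\B_1$, we have $G_j\to G$ locally uniformly in $\B_1\setminus\{0\}$, with $-\Delta_p^HG=VG^{p-1}$. By dominated convergence and \eqref{bubble}, the flux of $G$ is
\begin{equation}\label{fluxG}
r^{N-1}J=(\alpha\kappa)^{p-1}+O(\|V\|_\infty r^p).
\end{equation}

We claim that $G\ge\kappa\Gamma$. Given $\kappa'<\kappa$ and $L>1$, compare $v_j$ with $\kappa'(\Gamma-(L\rho_j)^{-\alpha})$ in $\B_{L\rho_j}\setminus\B_{L_0}$, where $L_0$ is such that $U_0>\kappa'\Gamma$ on $\partial\B_{L_0}$. In case (i) we remove a small ball around the singular point, where $u\to\infty$ by Lemma \ref{min}. In case (ii) we remove the image of $\B_2$. This is allowed because, in the original variables, the barrier is at most $o(r_j^{-a})$ on $\partial\B_2$. Letting $j\to\infty$, $L\to\infty$ and $\kappa'\to\kappa$ proves the claim.

\emph{Step 3: $V\equiv0$ and $\min_{\partial\B_r}G=\kappa r^{-\alpha}$ for $r<1$.} Lemma \ref{poh} gives
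\begin{equation}\label{pos}
\Po(G_j,r)\ge c\int_{\B_r}V_jG_j^p\ge0\qquad\text{for a.e. }r<1.
\end{equation}
The left side is bounded in $L^1(1/4,1/2)$, so $V\Gamma^p$ is integrable near $0$. Thus $V\equiv0$ or $\alpha p<N$, and the latter means $p>\alpha$. In both cases $\|V\|_\infty r^p=O(r^{\alpha+\delta})$ for some $\delta>0$.

By Theorem \ref{T3} and \eqref{fluxG}, $\tau^\alpha G(\tau\,\cdot)\to\kappa\Gamma$ as $\tau\to0$. For $\kappa'>\kappa$ we may therefore bound $G$ in $\B_{1/2}\setminus\{0\}$ by the radial function with flux $(\alpha\kappa')^{p-1}+C\|V\|_\infty r^p$ that equals $\max_{\partial\B_{1/2}}G$ on $\partial\B_{1/2}$. Letting $\kappa'\to\kappa$, we see that $\phi=G-\kappa\Gamma\ge0$ is bounded near $0$.

Apply Lemma \ref{means} to $\tau^\alpha G_j(\tau\,\cdot)$, with $\tau$ small, and let $j\to\infty$. In the limit the error term is $O(\tau^{2\alpha})$ and the potential part of $\Po$ is $O(\tau^{\alpha+\delta})$. Moreover $rs/p'=a\kappa\Gamma+O(\tau^{\alpha+\delta})$ by \eqref{fluxG}. So \eqref{pos} gives
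\[
0\le-a(\alpha\kappa)^{p-1}\tau^\alpha\int_{1/2}^2\bar\phi(\tau r)\,dr+o(\tau^\alpha)\qquad\text{as }\tau\to0 .
\]
Hence $\liminf_{r\to0}\min_{\partial\B_r}\phi=0$. By Lemma \ref{min}, $\min_{\partial\B_r}\phi$ is a nonnegative concave function of $\Gamma\in(1,\infty)$. It is thus nondecreasing in $\Gamma$, and so it vanishes identically. Now \eqref{flux} excludes $\inf V>0$.

\emph{Step 4: $\rho_j/D_j\to0$.} Otherwise $\lambda_j\rho_j\asymp d_j$ along a subsequence. On $\partial\B_{\lambda_j\rho_j}(x_j)$ we then have $u^{p-1}\le Cu(x_j)^{-1}d_j^{p-N}$. By \eqref{low}, $d_j^{N-p}u(x_j)\le Cr_j^{N-p}u(x_j^0)$, and \eqref{pick} gives $d_j\ge cr_j$. So $z_j$ is bounded, contrary to $V\equiv0$.

It follows that the $G_j$ are defined on balls exhausting $\R^N$, on which $v_j(\rho_j\,\cdot)\le2^N$. By the maximality of $\rho_j$,
\begin{equation}\label{contact}
\max_{\partial\B_1}G_j\to2\kappa .
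\end{equation}

\emph{Step 5: the limit in $\R^N$.} By (E4), the right sides of \eqref{Gj} converge to a Radon measure $\nu$. Write the last term of \eqref{Gj} as $\Theta_j^pG_j^{p-1}$, where $\Theta_j=\rho_jv_j(\rho_j\,\cdot)^{1/a}$. Suppose that the $\Theta_j$ are unbounded on a compact subset of a ball $B$, and let $y_j$ maximize $\operatorname{dist}(\cdot,\partial B)\,\Theta_j$. By (E3), the ball of radius $1/\Theta_j(y_j)$ about $y_j$ carries mass at least
\[
c\,\Theta_j(y_j)^{p-N}G_j(y_j)^{p-1}=c/v_j(\rho_jy_j)\ge c\,2^{-N}=:\nu_* .
\]
Let $\Sigma$ consist of the origin and of the atoms of $\nu$ of mass at least $\nu_*$. This set is locally finite, and the $\Theta_j$ are locally bounded outside it. By (E3), $G_j\to G$ locally uniformly in $\R^N\setminus\Sigma$. Hence $\Delta_p^HG=0$ there, and $\nu$ is concentrated on $\Sigma$. As in Step 2, $G\ge\kappa\Gamma$. By (E4), $G\to\infty$ at each point of $\Sigma$.

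The proof of Lemma \ref{min} now shows that $\min_{\partial\B_r}G$ is a concave function of $\Gamma\in(0,\infty)$. By Step 3 it equals $\kappa\Gamma$ for all $r$. Then $\nu(\R^N)<\infty$ by (E4). So $\Sigma$ is finite, and $G\asymp\Gamma$ near infinity by (E3). Theorem \ref{T3} yields $R^\alpha G(R\,\cdot)\to\kappa\Gamma$ as $R\to\infty$. By the convergence of the fluxes and \eqref{fluxG},
\[
\nu(\R^N)=N|\B_1|(\alpha\kappa)^{p-1}=\nu(\{0\}).
\]
Thus $\Sigma=\{0\}$, and $G=\kappa\Gamma$ by Theorem \ref{T3}. This contradicts \eqref{contact}.
\end{proof}

\section{A monotonicity formula}\label{S4}

Let $u$ be continuous and $-\Delta_p^Hu=g>0$ near a closed annulus $A$ centred at $0$, with $g$ continuous. Let $I\subset(0,\infty)$ be a compact interval such that $u>\max I$ on the inner sphere and $u<\min I$ on the outer one. We set $u=+\infty$ in the hole of $A$, and consider only points and balls inside the outer sphere. Define
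\[
\Omega_t=\{u>t\},\qquad d_t(z)=\operatorname{dist}(z,\partial\Omega_t),\qquad m_z(\ell)=\min_{\overline{\B_\ell(z)}}u .
\]
As in Lemma \ref{min}, $\min\{m_z,\max I\}$ is a concave nondecreasing function of $\ell^{-\alpha}$. For continuous $\chi$ supported in the interior of $I$, put
\[
\mathcal N(u,\chi)=\iint\chi(m_z(\ell))\,|m_z'(\ell)|^{p+1}\,d\ell\,dz .
\]

\begin{lem}\label{cont}
$\mathcal N(u,\chi)$ is finite, and it is continuous under the convergence of Lemma \ref{comp}.
\end{lem}

\begin{proof}
For $\ell\ge\delta>0$, the concavity shows that along the sequence the derivatives $m_z'$ are uniformly bounded where $\chi(m_z)\neq0$, and converge almost everywhere. So this part of the integral converges.

If $\ell<\delta$ is small and $m_z(\ell)\in I$, then $\B_{4\ell}(z)\subset A$. By concavity, $|m_z'(\ell)|\le C\ell^{-1}\osc_{\B_{2\ell}(z)}u$. We use the H\"older bound of (E2) for one factor and the oscillation bound for the others:
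\[
|m_z'(\ell)|^{p+1}\le C\ell^{\beta-1}\Big(1+\fint_{\B_{4\ell}(z)}h^p\Big).
\]
By Fubini's theorem, the part $\ell<\delta$ is at most $C\delta^\beta$, uniformly along the sequence.
\end{proof}

If $u$ solves \eqref{gen} with $V=\gamma r^{-p}$, we define
\[
\M(u,\chi)=\frac{\mathcal N(u,\chi)}{p'}+\frac1{p^*}\int\chi(t)\int_{\Omega_t}\Big(\varepsilon t^{p^*}+\frac{\gamma t^p}{r^p}\Big)dz\,dt-\frac1{p^*}\int_A\chi(u)\,u\,h^p\,dx .
\]
By Lemmas \ref{comp} and \ref{cont}, $\M$ is continuous under locally uniform convergence. If $u$ is radial and decreasing, then $m_z(\ell)=u(r(z)+\ell)$, and a direct computation gives
\begin{equation}\label{Mrad}
\M(u,\chi)=|\B_1|\,\Po(u)\int\chi\,dt .
\end{equation}

\begin{prop}\label{mono}
Let $u$ solve \eqref{P}, and let $\eta\ge0$ be a $C^1$ function supported in the interior of $I$. Then
\[
\M(u,\eta')\ge\gamma\int\eta(t)\,t^{p-1}\,\mathcal G(t)\,dt,\qquad
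\mathcal G(t):=\int_{\Omega_t}\Big(\frac1{(r+d_t)^p}-\frac{N-p}{N\,r^p}\Big)dz .
\]
\end{prop}

\begin{proof}
In Steps 1 and 2, $u$ and $H$ stand for the approximations of Lemma \ref{approx}, and $g>0$ is their right side. On $\{\nabla u\ne0\}$ put $n=\nabla H(\xi)$ and $\K=\dv n$. There
\begin{equation}\label{split}
g=\dv(h^{p-1}n)=-(p-1)h^{p-2}D^2u[n,n]+\K h^{p-1}.
\end{equation}

\emph{Step 1: one centre.} Fix $z$. As $g>0$, $u$ has no local minima, by (E4). Together with the concavity, this shows that $\ell\mapsto t=m_z(\ell)$ is decreasing and locally bi-Lipschitz for $t<u(z)$ in the interior of $I$. Its inverse is $\ell=d_t(z)$. Let $y=\pi_t(z)$ be a measurable choice of a nearest point of $\partial\Omega_t$. It minimizes $u$ on $\overline{\B_\ell(z)}$, so $\xi(y)=h(y)\nabla r(y-z)$.

The function $\ell'\mapsto u(z+\ell'(y-z)/\ell)$ touches $m_z$ from above at $\ell$. Hence, for a.e.\ $\ell$,
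\[
h(y)=-m_z'(\ell)>0,\qquad n(y)=\frac{y-z}{\ell},\qquad m_z''(\ell)\le D^2u(y)[n,n].
\]
The singular part of $m_z''$ is nonpositive. So \eqref{split} gives, in the sense of measures on $\{t<u(z)\}$,
\[
-\frac{d}{dt}\,\frac{h^p(\pi_tz)}{p'}\ge\big(g-\K_+h^{p-1}\big)(\pi_tz).
\]
If $u(z)\in I$, then $h(\pi_tz)\to h(z)$ as $t\uparrow u(z)$. Multiply by $\eta$, integrate by parts in $t$, and integrate in $z$. This yields
\begin{equation}\label{step1}
\frac{\mathcal N(u,\eta')}{p'}\ge\frac1{p'}\int_A\eta(u)h^p+\int\eta(t)\int_{\Omega_t}\big(g-\K_+h^{p-1}\big)(\pi_tz)\,dz\,dt .
\end{equation}

\emph{Step 2: the curvature term.} The set $\Sigma_t=\{u=t,\ \nabla u\neq0\}$ is a $C^2$ hypersurface, with Euclidean unit normal $\nu=\xi/|\xi|$. The range of $Dn=-D^2H(\xi)D^2u$ is tangent to $\Sigma_t$. Its restriction to the tangent space has real eigenvalues $\kappa_1,\dots,\kappa_{N-1}$, whose sum is $\K$. The map $(y,\ell)\mapsto y-\ell n(y)$ has Jacobian $H(\nu)\prod_i(1-\ell\kappa_i)$.

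If $y=\pi_t(z)$ and $\ell=d_t(z)$, then $\B_\ell(z)\subset\Omega_t$ touches $\Sigma_t$ at $y$, so $\ell\kappa_i\le1$ for all $i$. By the area formula and the arithmetic--geometric mean inequality,
\begin{align*}
\int_{\Omega_t}(\K_+h^{p-1})(\pi_tz)\,dz
&\le\int_{\Sigma_t\cap\{\K>0\}}\K h^{p-1}H(\nu)\int_0^{\frac{N-1}{\K}}\Big(1-\frac{\ell\K}{N-1}\Big)^{N-1}d\ell\,d\mathcal H^{N-1}\\
&\le\frac{N-1}{N}\int_{\Sigma_t}h^{p-1}H(\nu)\,d\mathcal H^{N-1}
\end{align*}
for a.e.\ $t$. We insert this in \eqref{step1}, and use the coarea formula and $\frac{N-1}N-\frac1{p'}=\frac1{p^*}$:
\begin{equation}\label{step2}
\frac{\mathcal N(u,\eta')}{p'}+\frac1{p^*}\int_A\eta(u)h^p\ge\int\eta(t)\int_{\Omega_t}g(\pi_tz)\,dz\,dt .
\end{equation}

\emph{Step 3: the limit.} By the triangle inequality,
$g(\pi_tz)\ge t^{p^*-1}+\gamma t^{p-1}(r(z)+d_t(z))^{-p}-o(1)$,
uniformly along the approximation. The functions $\mathbf 1_{\Omega_t}(z)$ and $\mathbf 1_{\Omega_t}(z)d_t(z)$ are monotone in $t$, so they converge for a.e.\ $(z,t)$. By Lemmas \ref{comp} and \ref{cont}, the original $u$ and $H$ satisfy
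\[
\frac{\mathcal N(u,\eta')}{p'}+\frac1{p^*}\int_A\eta(u)h^p\ge\int\eta(t)\int_{\Omega_t}\Big(t^{p^*-1}+\frac{\gamma t^{p-1}}{(r+d_t)^p}\Big)dz\,dt .
\]
Finally, testing \eqref{P} with $u\eta(u)$ gives
\[
\int_A\big(\eta(u)+u\eta'(u)\big)h^p=\int\!\!\int_{\Omega_t}\partial_t\Big[\eta(t)\Big(t^{p^*}+\frac{\gamma t^p}{r^p}\Big)\Big]dz\,dt .
\]
Eliminating $\int_A\eta(u)h^p$ and using $p/p^*=(N-p)/N$, we obtain the result.
\end{proof}

The quantity $\mathcal G$ controls the distance of $\Omega_t$ from a centred ball.

\begin{lem}\label{geo}
If $\Omega_t\subset\B_L$ and $|\Omega_t|=|\B_R|$, then
\[
\mathcal G(t)\ge\frac{p}{NL^{p+1}}\int_{\Omega_t\triangle\B_R}|r-R|\,dz .
\]
\end{lem}

\begin{proof}
The function $k(r)=r^{-p}+pL^{-p-1}r$ is nonincreasing on $(0,L]$. Let $(b_0,b_1)$ be a component of the intersection of $\Omega_t$ with a ray from the origin. On it $r+d_t\le b_1$, and so
\[
\int_{b_0}^{b_1}k(r+d_t)\,r^{N-1}dr\ge k(b_1)\frac{b_1^N-b_0^N}{N}\ge\Big[\frac{kr^N}{N}\Big]_{b_0}^{b_1}=\int_{b_0}^{b_1}\Big(k+\frac{rk'}{N}\Big)r^{N-1}dr .
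\]
Summing over components and integrating over rays, we get $\mathcal G(t)\ge pL^{-p-1}\int_{\Omega_t}(r/N-d_t)$.

Since $(\Omega_t\cap\{d_t>s\})+\B_s\subset\Omega_t$, the Brunn--Minkowski inequality gives $|\Omega_t\cap\{d_t>s\}|\le|\B_1|(R-s)_+^N$. Hence $\int_{\Omega_t}d_t\le\frac{R|\B_R|}{N+1}=\frac1N\int_{\B_R}r$. It remains to note that $\int_{\Omega_t}r-\int_{\B_R}r=\int_{\Omega_t\triangle\B_R}|r-R|$.
\end{proof}

\section{Proof of the main results}\label{S5}

Let $u$ be as in Theorem \ref{T1}. The functions $w_R=u(R\,\cdot)/m(R)$ solve \eqref{gen} with $V=\gamma r^{-p}$ and $\varepsilon=(R^am(R))^{p^*-p}$. By Proposition \ref{upper}, $\varepsilon$ stays bounded as $R$ tends to the end. By (E2) and (E3), $M\le Cm$ near the end, and every sequence $w_{R_j}$ has a subsequence that converges locally uniformly in $\R^N\setminus\{0\}$ to a positive solution $w$. We call $w$ a \emph{limit profile}.

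The levels \emph{near the end} are the large ones in case (i) and the small ones in case (ii). Since $M\le Cm$ and $-rm'\ge cm$, Section \ref{S4} applies to every compact interval of such levels. Moreover, if $|\Omega_t|=|\B_{R(t)}|$, then
\begin{equation}\label{levels}
\B_{R(t)/C}\subset\Omega_t\subset\B_{CR(t)},\qquad t\asymp m(R(t)).
\end{equation}
Fix $0\le\chi\in C_c(1,2)$ with $\int\chi=1$, and let $\chi_\tau=\tau^{-1}\chi(\cdot/\tau)$. By scaling,
\begin{equation}\label{scale}
\M(u,\chi_{m(R)})=(R^am(R))^p\,\M(w_R,\chi),\qquad\Po(u)=(R^am(R))^p\,\Po(w_R).
\end{equation}

\begin{prop}\label{ends}
On a neighbourhood of the end,
\begin{equation}\label{var}
\int r^{-p}m^{p-2}(u-\bar u)^2\,dx<\infty .
\end{equation}
Every limit profile $w=\lim w_{R_j}$ is radial, and $\Po(w_{R_j})\to\Po(w)$. Moreover $\M(u,\chi_{m(R)})\to|\B_1|\Po(u)$ as $R$ tends to the end.
\end{prop}

\begin{proof}
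For $\tau_1<\tau_2$, apply Proposition \ref{mono} with $\eta'=\chi_{\tau_1}-\chi_{\tau_2}$. Since $\mathcal G\ge0$,
\begin{equation}\label{gain}
\gamma\int_{2\tau_1}^{\tau_2}t^{p-1}\mathcal G(t)\,dt\le\M(u,\chi_{\tau_1})-\M(u,\chi_{\tau_2}).
\end{equation}
The right side is bounded, by \eqref{scale}, compactness and the continuity of $\M$. By Lemma \ref{geo} and \eqref{levels},
\begin{equation}\label{gain2}
\int\frac{t^{p-1}}{R(t)^{p+1}}\int_{\Omega_t\triangle\B_{R(t)}}|r-R(t)|\,dx\,dt<\infty,
\end{equation}
where $t$ runs over the levels near the end.

Let $t<t'\le Ct$ and $R=R(t)$. Test \eqref{P} with $\min\{(u-t)_+,t'-t\}$, cut off near the origin at a radius comparable to $R$. This gives $\int_{\{t<u<t'\}}h^p\le C(t'-t)t^{p-1}R^{N-p}$. The coarea formula and the isoperimetric inequality give $\int_{\{t<u<t'\}}h\ge c(t'-t)R^{N-1}$. By H\"older's inequality, $|\{t<u<t'\}|\ge cR^N(t'-t)/t$, and so
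\[
R(t)-R(t')\ge cR(t)\,(t'-t)/t .
\]
Consider the radial function $u^*(x)=\sup\{t:R(t)>r(x)\}$, which is comparable to $u$. If $t$ lies strictly between $u(x)$ and $u^*(x)$, then $x\in\Omega_t\triangle\B_{R(t)}$, and the last inequality gives $|r-R(t)|\ge cr|t-u^*|/m$. Thus \eqref{gain2} and Fubini's theorem yield $\int r^{-p}m^{p-2}(u-u^*)^2<\infty$. This implies \eqref{var}.

If $R_j^am(R_j)\ge c$, then $w$ is radial by \eqref{var}. If $R_j^am(R_j)\to0$, it is radial by Theorem \ref{T3}. In both cases $w'<0$ by Lemma \ref{min}, so Lemmas \ref{comp} and \ref{means} give $\Po(w_{R_j})\to\Po(w)$. By \eqref{Mrad}, $\M(w_{R_j},\chi)\to|\B_1|\Po(w)$. The last assertion now follows from \eqref{scale}.
\end{proof}

In particular,
\begin{equation}\label{ratio}
M(r)/m(r)\to1\qquad\text{at the end.}
\end{equation}

\begin{proof}[Proof of Theorem \ref{T1}]
\emph{Case 1: $\Po(u)=0$.} By \eqref{scale} and Proposition \ref{ends}, every limit profile has $\Po(w)=0$. If $R_j^am(R_j)\to0$, then $w$ solves \eqref{hom}, and $\Po(w)=r^{N-p}w^pQ(b)/p$. So $w=r^{-\mu_1}$ or $w=r^{-\mu_2}$. Otherwise $w$ is a multiple of a dilation of $U_\gamma$, by Lemma \ref{ode}.

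Suppose that $r^am\not\to0$ at the end. Since $r^aU_\gamma\to0$ at $0$ and at $\infty$, we still have $\liminf r^am=0$. So there are intervals tending to the end, with $r^am\ge c$ at their endpoints, on which the minimum of $r^am$ tends to zero. Let $R_j$ be the minimum points. By (E3), their logarithmic distance from the endpoints tends to infinity. Then $r^aw=r^{a-\mu_i}$ has a minimum at $r=1$, which is impossible.

Hence $r^am\to0$, and every limit profile is $r^{-\mu_1}$ or $r^{-\mu_2}$. By continuity, $m(2R)/m(R)$ converges to $2^{-\mu_i}$ for one $i$, so $u=r^{-\mu_i+o(1)}$. As $r^am\to0$, we have $i=1$ at the origin and $i=2$ at infinity.

Consider the origin. For some $\delta>0$ we have $r^pu^{p^*-p}\le r^{2\delta}$ near $0$. For $\mu_1<\mu<a$ let $v=r^{-\mu}\exp(-r^\delta/\delta)$. In \eqref{ric} we then have $b=(\mu+r^\delta)^{p-1}$, so that
\[
rb'-Q(b)\ge cr^\delta\ge r^pu^{p^*-p}\qquad\text{for }r\le r_0,
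\]
with $r_0$ independent of $\mu$. Since $u/v\to0$ at the origin, Lemma \ref{cp}(ii) gives $u\le M(r_0)v/v(r_0)$ in $\B_{r_0}\setminus\{0\}$. Letting $\mu\downarrow\mu_1$, we see that $r^{\mu_1}u$ is bounded.

In the same way we compare $u$ from below with the subsolutions $r^{-\mu}$, $\mu\uparrow\mu_1$. This gives $r^{\mu_1}m(r)\ge r_1^{\mu_1}m(r_1)$ for $r<r_1$. So $r^{\mu_1}m$ has a finite positive limit, and by \eqref{ratio} so does $r^{\mu_1}u$.

At infinity the argument is identical. The supersolutions are $r^{-\mu}\exp(-r^{-\delta}/\delta)$ with $\mu\uparrow\mu_2$, and the subsolutions are $r^{-\mu}$ with $\mu\downarrow\mu_2$.

\emph{Case 2: $\Po(u)\ne0$.} As $\Po(w_R)$ is bounded, \eqref{scale} gives $u\asymp r^{-a}$. We use the function $E$ of Appendix \ref{app}. Every limit of $R^au(R\,\cdot)$ is a positive radial solution with $E=\Po(u)$. Hence $\Po(u)\in[E_*,0)$, and
\[
(Y,Z)=(r^a\bar u,\ r^{N/p'}J)
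\]
approaches the orbit $O=\{E=\Po(u)\}$ at the end. If $\Po(u)=E_*$, then $O$ is a point, and we conclude by \eqref{ratio}.

Otherwise $O$ is a periodic orbit, of period $T$, on which $\nabla E\neq0$. Apply Lemma \ref{means} to $R^au(R\,\cdot)$ for dyadic $R$. Recall that $(r^{N-1}J)'=r^{N-1}\bar g$. By Taylor's formula, the mean of a power of $r^au$ differs from the same power of $Y$ by $O(r^{2a}\,\overline{(u-\bar u)^2})$. In the variable $s=\log r$ we obtain
\[
\dot Y=-E_Z(Y,Z)+e_1,\qquad\dot Z=E_Y(Y,Z)+e_2,\qquad E(Y,Z)=\Po(u)+e_3,
\]
where $e_1,e_2,e_3$ are integrable in $s$ near the end, by \eqref{var}.

Extend the time parameter of $O$ to a smooth map $\vartheta$ from a neighbourhood of $O$ to $\R/T\mathbb Z$. The distance of $(Y,Z)$ from $O$ is at most $C|e_3|$. Therefore
\[
\frac{d}{ds}\vartheta(Y,Z)=1+O(|e_1|+|e_2|+|e_3|),
\]
and $\vartheta(Y,Z)-s$ has a limit. So there is a single Fowler solution $U$ with $\bar u/U\to1$. By \eqref{ratio}, $u/U\to1$.
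\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
By Proposition \ref{upper} at both ends, $u\le Cr^{-a}$ in $\R^N\setminus\{0\}$. With Lemma \ref{min}, this shows that \eqref{levels} and \eqref{gain} hold for all positive levels. Let $\tau_1\to0$ and $\tau_2\to\infty$ in \eqref{gain}. By Proposition \ref{ends}, both terms on the right tend to $|\B_1|\Po(u)$, and this is the same number at the two ends by Lemma \ref{poh}. As $\gamma>0$, we get $\mathcal G(t)=0$ for a.e.\ $t$. By Lemma \ref{geo}, almost every superlevel set of $u$ is a centred ball up to a null set. So the continuous function $u$ is radial, and Lemma \ref{ode} completes the proof.
\end{proof}

\appendix
\section{Radial solutions}\label{app}

The radial equation does not depend on $H$, and its analysis is known; see \cite{AFP,Le2}. We include the short argument. Let $U$ be a positive radial solution of \eqref{P} in $\R^N\setminus\{0\}$. By Lemma \ref{min}, $U'<0$. In the variable $s=\log r$, the positive functions $Y=r^aU$ and $Z=r^{N/p'}|U'|^{p-1}$ solve
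\[
\dot Y=-E_Z,\qquad\dot Z=E_Y,\qquad E(Y,Z)=\frac{Z^{p'}}{p'}-aYZ+\frac{\gamma Y^p}{p}+\frac{Y^{p^*}}{p^*},
\]
and $E=\Po(U)$. Put $E_*=-(C_H-\gamma)^{N/p}/N$.

\begin{lem}\label{ode}
We have $\Po(U)\in[E_*,0]$, and each value in this interval is attained by exactly one solution up to dilation. If $\Po(U)<0$, then $U$ is a Fowler solution. If $\Po(U)=0$, then $r^{\mu_1}U$ and $r^{\mu_2}U$ have finite positive limits at $0$ and at $\infty$ respectively; this solution is $U_\gamma$.
\end{lem}

\begin{proof}
The function $E$ is nonnegative on the axes and strictly convex in $Z$, with
\[
\min_ZE=-(C_H-\gamma)Y^p/p+Y^{p^*}/p^* .
\]
So its only critical point in the open quadrant is the minimum, where $E=E_*$. For $E_*<e<0$, the level $\{E=e\}$ is a closed curve in the open quadrant, hence a periodic orbit.

For $b=Z/Y^{p-1}$ we have
\[
\frac{pE}{Y^p}=Q(b)+\frac p{p^*}Y^{p^*-p},\qquad\dot b=Q(b)+Y^{p^*-p}=\frac{pE}{Y^p}+\frac pNY^{p^*-p}.
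\]
If $E>0$, then $\dot b\ge c>0$ on $\R$, which contradicts $b>0$. If $E=0$, then $Y^{p^*-p}=-p^*Q(b)/p$ and $\dot b=-Q(b)/a$. Thus $b$ increases from $\mu_1^{p-1}$ to $\mu_2^{p-1}$, converges exponentially at $\pm\infty$, and is unique up to translation. Since $-rU'/U=b^{1/(p-1)}$, the stated limits follow, and $U\in\D^{1,p}(\R^N)$.
\end{proof}

\end{document}
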